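\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{mainthm}{Main theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\cut}{\mathsf{cut}}
\newcommand{\mesh}{\mathsf{mesh}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}
\title{Property (T) and Few Generators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
    We prove that the profinite completion of a group with property (T), or merely $(\tau)$, has rank gradient zero, and that the abelianizations of its finite-index subgroups grow subexponentially along every cofinal chain.

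    The proof yields a new obstruction to expansion in finite groups. As an application, we exhibit $2$-generated finite groups, all of whose composition factors are $\Alt(5)$, that cannot be made into expanders of bounded degree.
\end{abstract}
\maketitle

\section{Introduction}
The finite quotients of a group $\Gamma$ with Kazhdan's property (T) form a family of expanders, and one would like to know what this forces on their structure. Few general constraints are known. If $\Lambda\le\Gamma$ has index $m$, then $\Lambda$ is generated by $O(m)$ elements by Schreier's formula, and $|\Lambda^\ab|\le e^{O(m)}$ by a theorem of Lubotzky and Weiss~\cite{LW}. There is also a bound on the number of representations of each dimension~\cite{HRV}, which for finite quotients follows from the previous two~\cite{Jez}. For a single subgroup of an expanding finite group, the estimates of Schreier and of Lubotzky--Weiss both have the right order of magnitude; see~\cite[\S1.2]{Jez}.

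The known examples leave room for hope that little else is required. Bartholdi and Kassabov~\cite{BK} construct groups with property (T) that map onto $\Alt(n)^{\times f(n)}$ for infinitely many $n$, with $f$ superpolynomial. Sabatini asks whether boundedly generated finite groups that obey the constraints above can always be made into expanders, and in particular whether this is so when all their composition factors are non-abelian~\cite[Questions~1.1 and~4.4]{Sab}. Jezernik shows that the number of generators may have to be increased, and records both questions as open~\cite{Jez}.

We show that there is a further constraint, which becomes visible when many nested subgroups are considered together: the two estimates can be nearly attained only a bounded number of times. We write $d(G)$ for the minimal number of generators of $G$, in the topological sense if $G$ is profinite, and $\widehat\Lambda$ for the profinite completion of $\Lambda$.
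\begin{mainthm}[= Corollary~\ref{coro:main}]
    Let $\Gamma$ be a finitely generated group with property (T), or merely $(\tau)$. For every $\delta>0$ there is a finite-index subgroup $\Gamma_\delta\le\Gamma$ such that all finite-index subgroups $\Lambda\le\Gamma_\delta$ satisfy
    \[
        d(\widehat\Lambda)\le\delta\,[\Gamma:\Lambda]\qquad\text{and}\qquad|\Lambda^\ab|\le e^{\delta[\Gamma:\Lambda]}.
    \]
\end{mainthm}

Thus $\widehat\Gamma$, if infinite, has rank gradient zero. Moreover, along every \emph{cofinal} chain $(\Lambda_j)$, namely one that eventually enters each finite-index subgroup, both $\log|H_1(\Lambda_j,\Z)|$ and $\max_p\dim H_1(\Lambda_j,\F_p)$ are $o([\Gamma:\Lambda_j])$.

The result comes from an explicit inequality, which applies equally well to finite groups. If a Cayley graph on $D$ generators has spectral gap $\gamma$, then in any subnormal series at most $5D\rho^{-1}\log(3/\gamma)$ factors need more than $\rho$ times their index many generators (Theorem~\ref{thm:tower}). The exponent of $\rho$ in that theorem is optimal (Theorem~\ref{thm:sharp}). A variant answers both of Sabatini's questions in the negative: there are $2$-generated groups $G$, with all composition factors $\Alt(5)$, that need at least a constant times $\sqrt{\log\log\log|G|}$ generators in order to expand (Corollary~\ref{coro:alt}).

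Rank gradient was introduced by Lackenby~\cite{Lac05}, and related to cost by Ab\'ert and Nikolov~\cite{AN}. Its vanishing is known, in a stronger form, for lattices of higher rank~\cite{AGN,FMW}, by arguments that use their structure rather than a spectral gap. Two earlier results are closest to ours. Lackenby~\cite{Lac10} proves that a finitely presented group having an abelian $p$-series with rapid descent is large. Since groups with (T) are quotients of finitely presented ones~\cite{Sha}, their pro-$p$ completions therefore cannot have positive rank gradient. His argument needs a finite presentation and a fixed prime, while ours uses no relations. Hutchcroft and Pete~\cite{HP} prove that infinite groups with (T) have cost $1$, by means of actions that need not be profinite. We borrow from them the idea of alternately merging and splitting clusters; see also the optimal partitions of Grabowski, Jard\'on-S\'anchez and Mellick~\cite{GJM}. The new point is that a large finite quotient lets one perform the splitting in a \emph{finite} cover. The pigeonhole arguments that locate this cover are in the spirit of~\cite{LW,HRV,Jez}.

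\subsection{Properties (T) and \texorpdfstring{$(\tau)$}{(tau)}}
Throughout, $\Gamma$ is a group with a fixed tuple $S=(s_1,\dots,s_D)$ of elements. A finite $\Gamma$-set $X$ is viewed as a graph with $D|X|$ edges $(x,i)$, the edge $(x,i)$ going from $x$ to $s_ix$. Its \emph{spectral gap} $\gamma(X)$ is the largest $\gamma\in[0,2]$ such that
\begin{equation}\label{eq:gap}
    \frac1{2D}\sum_{i=1}^D\|s_if-f\|^2\ge\gamma\|f\|^2\quad\text{for all $f\in\ell^2(X)$ with sum zero.}
\end{equation}
If $\Lambda'\le\Lambda$ then $\gamma(\Gamma/\Lambda')\le\gamma(\Gamma/\Lambda)$, as one sees by pulling functions back.

A group generated by $S$ has \emph{property $(\tau)$} if $\gamma(\Gamma/\Lambda)$ is bounded away from $0$ as $\Lambda$ ranges over the finite-index subgroups. Property (T) asks for the inequality in~\eqref{eq:gap}, with a fixed $\gamma>0$, in every unitary representation without non-zero invariant vectors. It implies $(\tau)$, and this is all we use of it. Likewise, a profinite group $G$ \emph{has a spectral gap} if, for some finite tuple $S$ in $G$, the numbers $\gamma(G/U)$ are bounded away from $0$ as $U$ ranges over the open subgroups.

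\section{Partitions}
We bound spectral gaps from above by exhibiting partitions into small parts that cut few edges.

\begin{definition}
    Let $\cP$ be a partition of a finite $\Gamma$-set $X$. The \emph{measure} of $A\subseteq X$ is $|A|/|X|$, and $\mesh(\cP)$ is the largest measure of a part of $\cP$. An edge is \emph{cut} if its ends lie in different parts, and $\cut(\cP)$ is the proportion of edges that are cut.
\end{definition}

Both quantities are unchanged when $\cP$ is pulled back along a projection $\Gamma/\Lambda'\to\Gamma/\Lambda$. If $A$ has measure $a$, then~\eqref{eq:gap} applied to $\mathbf 1_A-a$ shows that at least $\gamma(X)D|A|(1-a)$ edges start in $A$ and end outside it. Summing over the parts, we get
\begin{equation}\label{eq:cut}
    \gamma(X)\le2\,\cut(\cP)\quad\text{whenever }\mesh(\cP)\le\tfrac12.
\end{equation}

We shall alternate between two operations. The first lowers the cut, at the price of doubling the mesh:
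\begin{lemma}\label{lem:merge}
    Let $0<\alpha\le1$, and let $\cP$ have mesh at most $\alpha/2$. Then there is a coarser partition $\cP'$, with at most $3/\alpha$ parts, such that
    \[
        \mesh(\cP')\le\alpha\qquad\text{and}\qquad\cut(\cP')\le(1-\alpha/5)\,\cut(\cP).
    \]
\end{lemma}
\begin{proof}
    As long as two parts have measure at most $\alpha/4$, replace them by their union. The mesh remains at most $\alpha/2$, and the cut does not increase. In the end, all parts except at most one have measure greater than $\alpha/4$. After adding an empty part if necessary, the number $q$ of parts is even and at most $4/\alpha+2$.

    Now unite the parts in pairs, following a uniformly random perfect matching. This leaves $q/2\le3/\alpha$ parts, each of measure at most $\alpha$. Two given parts are matched with probability $1/(q-1)\ge\alpha/5$, so every cut edge ceases to be cut with at least that probability. Some matching does as well as the average.
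\end{proof}

The second operation restores the mesh by passing to a cover. Consider finite-index subgroups $N\trianglelefteq\Lambda\le\Gamma$, and write $X=\Gamma/\Lambda$ and $Q=\Lambda/N$. Choose a representative $t_x\in\Gamma$ of each $x\in X$, and give the edge $(x,i)$ the \emph{label}
\[
    c(x,i)\coloneqq t_{s_ix}^{-1}\,s_i\,t_x\in\Lambda.
\]
The labels do not depend on $N$. The bijection $(x,g)\mapsto t_xg$ identifies $X\times Q$ with $\Gamma/N$, and the action becomes
\[
    s_i(x,g)=(s_ix,\;c(x,i)g).
\]
An edge is \emph{inside} a set if both its ends belong to that set. At most $D|A|$ edges are inside $A\subseteq X$.

\begin{lemma}\label{lem:split}
    Let $A\subseteq X$, and let $\widetilde A=A\times Q$ be its preimage in $\Gamma/N$.
    \begin{enumerate}
        \item If the labels of the edges inside $A$ do not generate $Q$, then $\widetilde A$ has a partition into sets of size at most $|\widetilde A|/2$ that cuts no edge inside $\widetilde A$.
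        \item If $|Q^\ab|>M^{D|A|}$ for an integer $M\ge3$, then $\widetilde A$ has a partition into sets of size at most $|\widetilde A|/2$ that cuts a proportion at most $3/M$ of the edges inside $\widetilde A$.
    \end{enumerate}
\end{lemma}
\begin{proof}
    (1) Let $K$ be the proper subgroup of $Q$ generated by the images of these labels, and take as parts the sets $A\times Kg$.

    (2) Divide $\R/\Z$ into $M$ arcs of equal length. There are more than $M^{D|A|}$ homomorphisms $Q\to\R/\Z$, so there are two whose values lie in a common arc at the label of each edge inside $A$. Their difference is a non-zero homomorphism $\chi$ that maps all these labels to within $1/M$ of $0$.

    Choose $\theta\in\R/\Z$ uniformly at random, and sort the points $(x,g)\in\widetilde A$ according to which of the three arcs $\theta+[j/3,(j+1)/3)$ contains $\chi(g)$. The image of $\chi$ is cyclic of some order $r\ge2$, and each arc contains at most $\lceil r/3\rceil\le r/2$ of its elements. The parts therefore have size at most $|\widetilde A|/2$. At the two ends of an edge inside $\widetilde A$ the values of $\chi$ differ by at most $1/M$, so that edge is cut with probability at most $3/M$. Some $\theta$ does as well as the average.
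\end{proof}

\section{Towers}
\begin{definition}
    A \emph{tower} of length $\ell$ in $\Gamma$ is a sequence of finite-index subgroups
    \[
        \Gamma\ge\Lambda_1\trianglerighteq N_1\ge\Lambda_2\trianglerighteq N_2\ge\dots\ge\Lambda_\ell\trianglerighteq N_\ell.
    \]
    Its \emph{layers} are the groups $Q_j=\Lambda_j/N_j$, and the \emph{index} of $Q_j$ is $m_j=[\Gamma:\Lambda_j]$.
\end{definition}

None of these subgroups need be normal in $\Gamma$, and omitting layers from a tower leaves a tower. Here is our basic inequality:
\begin{thm}\label{thm:tower}
    Consider a tower of length $\ell$ with $\gamma(\Gamma/N_\ell)\ge\gamma>0$, and let $0<\rho\le1$.
    \begin{enumerate}
        \item If $d(Q_j)>\rho\,m_j$ for all $j$, then
        \[
            \ell\le\frac{5D}\rho\log\frac3\gamma.
        \]
        \item If $|Q_j^\ab|>e^{\rho\,m_j}$ for all $j$, then
        \[
            \ell\le\frac{15D}\rho\,\log\frac{60D}{\rho\gamma}\,\log\frac6\gamma.
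        \]
    \end{enumerate}
\end{thm}
\begin{proof}
    (1) Set $\alpha=\rho/D$ and $j_0=\lceil\log_2(2/\alpha)\rceil$, and note that $j_0\le2/\alpha$. Since $\gamma\le2$ and $5\log(3/2)>2$, the claim is clear if $\ell\le j_0$. Assume therefore $\ell>j_0$. We construct partitions $\cP_j$ of $\Gamma/N_j$, for $j_0\le j\le\ell$, such that
    \[
        \mesh(\cP_j)\le\alpha/2\qquad\text{and}\qquad\cut(\cP_j)\le(1-\alpha/5)^{j-j_0}.
    \]
    All layers are non-trivial, so $\Gamma/N_{j_0}$ has at least $2^{j_0}\ge2/\alpha$ points, and we take for $\cP_{j_0}$ the partition into singletons.

    Given $\cP_{j-1}$, pull it back to $\Gamma/\Lambda_j$ and apply Lemma~\ref{lem:merge}. Each part $A$ of the resulting partition has at most $D\alpha m_j=\rho m_j<d(Q_j)$ edges inside it, so their labels do not generate $Q_j$. Pull this partition back to $\Gamma/N_j$, and subdivide each of its parts by Lemma~\ref{lem:split}(1). This brings the mesh down to at most $\alpha/2$ and cuts no further edge, so it yields $\cP_j$.

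    By~\eqref{eq:cut} we now have
    \[
        \gamma\le2e^{-\alpha(\ell-j_0)/5}\le2e^{2/5}e^{-\alpha\ell/5}\le3e^{-\alpha\ell/5},
    \]
    which is the claim.

    (2) This time set
    \[
        y=\frac{60D}{\rho\gamma}\ge30,\qquad M=\lceil y^2\rceil,\qquad\alpha=\frac\rho{D\log M},
    \]
    and define $j_0$ from $\alpha$ as before. Since $\log M\le3\log y$, it suffices to prove $\ell\le(5/\alpha)\log(6/\gamma)$, and we may again assume $\ell>j_0$.

    A subset $A\subseteq\Gamma/\Lambda_j$ of measure at most $\alpha$ satisfies $M^{D|A|}\le e^{\rho m_j}<|Q_j^\ab|$. We may thus repeat the construction with Lemma~\ref{lem:split}(2), and obtain partitions of mesh at most $\alpha/2$ with
    \[
        \cut(\cP_j)\le(1-\alpha/5)\,\cut(\cP_{j-1})+3/M.
    \]
    The terms $3/M$ contribute to $\cut(\cP_\ell)$ a total of at most
    \[
        \frac{15}{\alpha M}=\frac{15D\log M}{\rho M}\le\frac{15D}{\rho\sqrt M}\le\frac\gamma4.
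    \]
    Therefore~\eqref{eq:cut} gives $\gamma/2\le e^{2/5}e^{-\alpha\ell/5}+\gamma/4$, and so $\gamma\le6e^{-\alpha\ell/5}$.
\end{proof}

\begin{coro}\label{coro:profinite}
    Let $G$ be a profinite group with a spectral gap. For every $\delta>0$ there is an open subgroup $G_\delta$ such that, for all open $U\le G_\delta$ and all finite continuous quotients $Q$ of $U$,
    \[
        d(Q)\le\delta\,[G:U]\qquad\text{and}\qquad|Q^\ab|\le e^{\delta[G:U]}.
    \]
\end{coro}
\begin{proof}
    We may assume $\delta\le1$. If the claim fails, then every open subgroup of $G$ contains open subgroups $U\trianglerighteq N$ such that $U/N$ violates one of the two inequalities. Choosing each such pair inside the previous $N$, we obtain an infinite tower. Infinitely many of its layers violate the same inequality, and they form arbitrarily long towers that contradict Theorem~\ref{thm:tower} with $\rho=\delta$.
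\end{proof}

\begin{coro}\label{coro:main}
    Let $\Gamma$ be a finitely generated group with property $(\tau)$. For every $\delta>0$ there is a finite-index subgroup $\Gamma_\delta$ such that all finite-index subgroups $\Lambda\le\Gamma_\delta$ satisfy $d(\widehat\Lambda)\le\delta[\Gamma:\Lambda]$ and $|\Lambda^\ab|\le e^{\delta[\Gamma:\Lambda]}$.
\end{coro}
\begin{proof}
    Apply Corollary~\ref{coro:profinite} to $G=\widehat\Gamma$, and let $\Gamma_\delta$ be the preimage of $G_\delta$. The number $d(\widehat\Lambda)$ is the supremum of $d(Q)$ over the finite quotients $Q$ of $\Lambda$. Since $\Lambda$ is finitely generated, $|\Lambda^\ab|$ is likewise the supremum of $|Q^\ab|$.
\end{proof}

\begin{remark}
    By Corollary~\ref{coro:profinite}, a profinite group of positive rank gradient has no spectral gap, whatever the tuple $S$. In particular it has no dense subgroup with property (T), even if all its open subgroups have finite abelianization. This applies to the pro-$p$ completions of the torsion groups of Schlage-Puchta~\cite{SP}.
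\end{remark}

\begin{remark}
    Meshulam and Wigderson~\cite{MW} consider iterated group algebras $G_j=\F_{p_j}[G_{j-1}]\rtimes G_{j-1}$ and, for suitable primes $p_j$, make them into expanders of very slowly growing degree. The degree can never be bounded. Indeed, the kernels of the maps $G_\ell\to G_j$ form a tower with $d(Q_j)=m_j$, so by Theorem~\ref{thm:tower}(1) a Cayley graph of $G_\ell$ with gap $\gamma$ requires $D\ge\ell/(5\log(3/\gamma))$.
\end{remark}

\section{Simple quotients}
The indices in Theorem~\ref{thm:tower} grow like a tower of exponentials. We obtain a much better rate by splitting one part at a time, each in a cover of bounded degree.

\begin{definition}
    Let $T$ be a finite simple group, possibly of prime order. A subgroup $\Lambda$ has \emph{$T$-depth $k$} in $\Lambda_0$ if there is a chain $\Lambda_0\trianglerighteq\Lambda_1\trianglerighteq\dots\trianglerighteq\Lambda_k=\Lambda$ whose successive quotients are all isomorphic to $T$.
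\end{definition}

\begin{thm}\label{thm:simple}
    Let $\Lambda_0\le\Gamma$ have finite index, and let $0<\rho\le1$. Assume that every subgroup $\Lambda$ of $T$-depth at most $k$ in $\Lambda_0$ has more than $|T|^{\rho[\Gamma:\Lambda]}$ epimorphisms onto $T$. Then one of these subgroups satisfies
    \[
        \gamma(\Gamma/\Lambda)\le3\exp\Bigl(-\frac{\rho^2k}{30D^2}\Bigr).
    \]
\end{thm}
\begin{proof}
    Set $\alpha=\rho/D$ and $j_0=\lceil\log_2(2/\alpha)\rceil\le2/\alpha$. If $k<j_0$ then the right-hand side exceeds $2$, so assume $k\ge j_0$. The hypothesis provides a subgroup $\Lambda$ of $T$-depth $j_0$, and the partition of $\Gamma/\Lambda$ into singletons has mesh at most $\alpha/2$.

    We proceed in rounds, each starting and ending with a partition of mesh at most $\alpha/2$. A round begins with Lemma~\ref{lem:merge}, which produces at most $3/\alpha$ parts of measure at most $\alpha$. We then treat these parts one after the other.

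    Let $\Lambda$ be the current subgroup, and let $A\subseteq\Gamma/\Lambda$ be the preimage of the part to be treated. At most $\rho[\Gamma:\Lambda]$ edges are inside $A$, so two distinct epimorphisms $\phi,\psi\colon\Lambda\to T$ agree on all their labels. Set $N=\ker\phi\cap\ker\psi$. The group $\ker\phi/N\cong\psi(\ker\phi)$ is a normal subgroup of $T$, so $N$ has $T$-depth $1$ or $2$ in $\Lambda$. The labels lie in $\{g:\phi(g)=\psi(g)\}$, a proper subgroup of $\Lambda$ containing $N$, so they do not generate $\Lambda/N$. We pull the partition back to $\Gamma/N$, subdivide the preimage of $A$ by Lemma~\ref{lem:split}(1), and continue with $N$ in place of $\Lambda$.

    Once all parts have been treated, the mesh is again at most $\alpha/2$. The round has multiplied the cut by at most $1-\alpha/5$, and has increased the depth by at most $6/\alpha$. Without exceeding depth $k$, we may therefore perform
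    \[
        \ell=\lfloor\alpha(k-j_0)/6\rfloor\ge\alpha k/6-4/3
    \]
    rounds. By~\eqref{eq:cut}, the last subgroup has gap at most $2e^{-\alpha\ell/5}\le3e^{-\alpha^2k/30}$.
\end{proof}

\begin{remark}
    Suppose that $\gamma(\Gamma/\Lambda)\ge\gamma>0$ for all finite-index $\Lambda$, and set $C=6D\sqrt{\log(3/\gamma)}$. Theorem~\ref{thm:simple} shows that, for all $T$ and all $k\ge C^2$, \emph{every} finite-index subgroup of $\Gamma$ contains a subgroup $\Lambda$ of $T$-depth at most $k$ with at most $|T|^{C[\Gamma:\Lambda]/\sqrt k}$ epimorphisms onto $T$. For $T=\Z/p$ this gives $\dim H_1(\Lambda,\F_p)\le1+C[\Gamma:\Lambda]/\sqrt k$.
\end{remark}

We can now answer Sabatini's questions. The only property of $\Alt(5)$ that we need, besides simplicity, is Hall's count of its $19\cdot120$ generating pairs~\cite{Hall}.
\begin{coro}\label{coro:alt}
    There are $2$-generated finite groups $G_1,G_2,\dots$, all of whose composition factors are $\Alt(5)$, such that $\log\log\log|G_k|\le10k$ and every Cayley graph of $G_k$ on $D$ generators has spectral gap at most
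    \[
        3\exp\Bigl(-\frac{k-1}{30D^2}\Bigr).
    \]
    In particular, no group with property $(\tau)$ maps onto infinitely many $G_k$.
\end{coro}
\begin{proof}
    Let $T=\Alt(5)$ and let $F$ be free of rank $2$. Let $K_k$ be the intersection of the finitely many subgroups of $T$-depth at most $k$ in $F$. It is a characteristic subgroup, and we set $G_k=F/K_k$.

    Suppose that $\Lambda$ and $\Lambda'$ have finite $T$-depth in $F$, and that $(\Lambda'_j)$ is a chain leading to $\Lambda'$. Since $\Lambda\cap\Lambda'_j$ is subnormal in $\Lambda'_j$, its image in $\Lambda'_j/\Lambda'_{j+1}\cong T$ is trivial or all of $T$. Hence $\Lambda\cap\Lambda'$ has finite $T$-depth in $\Lambda$, and so in $F$. It follows that $K_k$ has finite $T$-depth, so all composition factors of $G_k$ are isomorphic to $T$.

    Each subgroup of $T$-depth at most $k$ has index at most $n=60^k$, so it contains the kernel of a homomorphism $F\to\Sym(n)$. There are $(n!)^2$ such homomorphisms, whence $|G_k|\le(n!)^{(n!)^2}$ and $\log\log\log|G_k|\le\log(3n^2)\le10k$.

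    Consider finally a subgroup of index $m$ and $T$-depth at most $k-1$ in $G_k$. Its preimage in $F$ is free of rank $m+1$, so has at least $19\cdot120\cdot60^{m-1}>60^m$ epimorphisms onto $T$. Their kernels have $T$-depth at most $k$ in $F$, and so contain $K_k$. Theorem~\ref{thm:simple} therefore applies to $\Gamma=\Lambda_0=G_k$ with any tuple $S$, with $\rho=1$, and with $k-1$ in place of $k$. The gap of the Cayley graph is at most that of any $G_k/\Lambda$, and the claim follows.
\end{proof}

This settles~\cite[Question~4.4]{Sab}. As explained there, boundedly generated groups without abelian composition factors satisfy the bounds of~\cite{LW} and~\cite{HRV}, so it also settles~\cite[Question~1.1]{Sab}.

\section{Abelian covers}
Consider an infinite tower whose graphs $\Gamma/N_j$ are expanders, and write $\rho_j=d(Q_j)/m_j$. Theorem~\ref{thm:tower} implies $\sum_j\rho_j^{1+\eta}<\infty$ for every $\eta>0$. Our last result is a converse, which shows that the factor $1/\rho$ cannot be replaced by $1/\rho^{1-\eta}$ in either part of that theorem:
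\begin{thm}\label{thm:sharp}
    For every $0<\eta<1$ there are $D$ and $c>0$ with the following property. Let $\Gamma$ be free on $s_1,\dots,s_D$, and let $(\rho_j)$ be a finite or infinite sequence of positive numbers with $\sum_j\rho_j^{1-\eta}\le c$. Then $\Gamma$ has a tower whose layers $Q_j$ are elementary abelian $2$-groups of rank at least $2\rho_jm_j$, and such that $\gamma(\Gamma/N_j)\ge1/4$ for all $j$.
\end{thm}

We use three known results. Let $X$ be a connected simple graph with $n$ vertices and edge set $E$, regular of degree $q\ge3$. For $\chi\colon E\to\R$, define the operator
\[
    (A_\chi f)(x)=\frac1q\sum_{y\sim x}\chi(xy)f(y).
\]
It satisfies $\|A_\chi\|\le\max|\chi|$. We write $\lambda(X)$ for the second largest eigenvalue of $A_1$, so that $\gamma(X)=1-\lambda(X)$ when $X$ is a $\Gamma$-set and $q=2D$.
\begin{enumerate}
    \item[(a)] For fixed $X$, the new eigenvalues of a uniformly random cover of $X$ have absolute value at most $2\sqrt{q-1}/q+o(1)$, with probability tending to $1$ as the degree of the cover tends to infinity (Bordenave--Collins~\cite{BC}).
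    \item[(b)] Let $q$ be fixed and $n\to\infty$, and suppose that every ball of radius $R$ in $X$ contains at most one cycle, with $R/(\log\log n)^2\to\infty$. Then a uniformly random $\chi\in\{\pm1\}^E$ satisfies $\|A_\chi\|\le2\sqrt{q-1}/q+o(1)$ with probability tending to $1$ (Mohanty--O'Donnell--Paredes~\cite{MOP}).
    \item[(c)] If $\cG\subseteq\{\pm1\}^E$ has measure $\nu>0$, and $t(\chi)$ is the Euclidean distance from $\chi$ to the convex hull of $\cG$, then the mean of $\exp(t(\chi)^2/8)$ over $\{\pm1\}^E$ is at most $1/\nu$ (Talagrand~\cite{Tal}).
\end{enumerate}

\begin{lemma}\label{lem:sign}
    Assume $q^\eta\ge256$, and let $\lambda\ge\max\{\lambda(X),1/2\}$. Suppose that $\chi\in\{\pm1\}^E$ may be written $\chi=\chi'+w$ with
    \[
        \max|\chi'|\le1,\qquad\|A_{\chi'}\|\le3/\sqrt q,\qquad\sum_{e\in E}w(e)^2\le32\rho n.
    \]
    Then all eigenvalues of $A_\chi$ are at most $\lambda+2^{12}q\rho^{1-\eta}$.
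\end{lemma}
\begin{proof}
    At most $32\rho qn$ edges have $|w(e)|>1/\sqrt q$. Let $B$ be the set of their ends, so that $|B|\le64\rho qn$. Separating the part of $w$ carried by these edges, we write $A_\chi=A'+A''$, where $\|A'\|\le4/\sqrt q$ and $\|A''\|\le2$, and all functions in the image of $A''$ are supported on $B$.

    Let $f$ be a real unit eigenvector of $A_\chi$ with eigenvalue $\mu\ge1/2$. Since $\|A'\|<\mu$,
    \[
        f=(\mu-A')^{-1}A''f=\sum_{k\ge0}\mu^{-k-1}(A')^kA''f.
    \]
    The $k$th term has $\ell^2$-norm at most $4(8/\sqrt q)^k$, and its support has size at most
    \[
        \min\{n,q^k|B|\}\le n\,(64\rho q^{k+1})^{1-\eta}.
    \]
    By the Cauchy--Schwarz inequality,
    \[
        \|f\|_1\le4\sqrt n\,(64\rho q)^{(1-\eta)/2}\sum_{k\ge0}(8q^{-\eta/2})^k\le8\sqrt n\,(64\rho q)^{(1-\eta)/2}.
    \]
    The component of $|f|$ along the constants has squared norm $\|f\|_1^2/n$, so
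    \[
        \mu=\langle A_\chi f,f\rangle\le\langle A_1|f|,|f|\rangle\le\lambda+\|f\|_1^2/n\le\lambda+2^{12}q\rho^{1-\eta}.\qedhere
    \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
    Choose $q=2D$ with $q^\eta\ge256$, and set
    \[
        c=2^{-14}/q,\qquad\lambda_j=\frac12+2^{12}q\sum_{i\le j}\rho_i^{1-\eta}\le\frac34.
    \]
    Let $N_0$ be a point stabilizer for the action of $\Gamma$ on $\Z/(q+1)$ in which $s_i$ adds $i$. Then $\Gamma/N_0$ is a complete graph, so $\lambda(\Gamma/N_0)\le\lambda_0$, and all its covers are simple graphs.

    Suppose that $N_{j-1}$ has been constructed with $\lambda(\Gamma/N_{j-1})\le\lambda_{j-1}$, and let $X$ be a random cover of $\Gamma/N_{j-1}$ with a large number $n$ of vertices. If a ball of radius $R=\sqrt{\log n}$ in $X$ contains two cycles, then it contains a connected subgraph with $O(R)$ vertices and one more edge than vertices. The expected number of such subgraphs is $e^{O(R)}/n$, which tends to $0$. By (a) and (b), we may therefore choose $X=\Gamma/\Lambda_j$ such that $\lambda(X)\le\lambda_{j-1}$ and $\rho_jn\ge1$, and such that
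    \[
        \cG=\{\chi\in\{\pm1\}^E:\|A_\chi\|\le3/\sqrt q\}
    \]
    has measure at least $1/2$.

    Set $r=\lceil2\rho_jn\rceil$, and pick $\chi_1,\dots,\chi_r\in\{\pm1\}^E$ independently and uniformly. Each of the $2^r-1$ products $\chi$ of a non-empty subfamily is uniformly distributed, so by (c) it has $t(\chi)^2>8(r+1)$ with probability at most $2e^{-r-1}<2^{-r}$. We may thus arrange that $t(\chi)^2\le8(r+1)\le32\rho_jn$ for all these products. Every $\chi'$ in the convex hull of $\cG$ has $\max|\chi'|\le1$ and $\|A_{\chi'}\|\le3/\sqrt q$, so Lemma~\ref{lem:sign} bounds the eigenvalues of each $A_\chi$ by $\lambda_j$.

    Let $Y=X\times\{\pm1\}^r$ be the cover of $X$ in which crossing an edge $e$ multiplies the second coordinate by $(\chi_1(e),\dots,\chi_r(e))$. Its spectrum is the union, with multiplicities, of those of $A_1$ and of the $2^r-1$ operators $A_\chi$. Hence $\lambda(Y)\le\lambda_j\le3/4$. In particular $Y$ is connected, so $Y=\Gamma/N_j$ for a subgroup $N_j\trianglelefteq\Lambda_j$ with $\Lambda_j/N_j\cong(\Z/2)^r$. This completes the induction.
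\end{proof}

Our results have two limitations. They concern finite quotients of sufficiently deep subgroups, so they bound $d(\widehat\Lambda)$ rather than $d(\Lambda)$, and they do not cover arbitrary chains of normal subgroups with trivial intersection. They also need many layers: the subgroups $\Lambda\le\Gamma_\delta$ can map onto $\Alt(n)^{\times f}$ only if $f\le(n!)^{\delta[\Gamma:\Lambda]}$, but we do not determine the largest exponent $f(n)$ that is possible for a group with property (T) itself, which is the problem raised in~\cite{BK}.

\begin{thebibliography}{99}
\bibitem{AGN} M.~Ab\'ert, T.~Gelander and N.~Nikolov, \emph{Rank, combinatorial cost, and homology torsion growth in higher rank lattices}, Duke Math. J. \textbf{166} (2017).
\bibitem{AN} M.~Ab\'ert and N.~Nikolov, \emph{Rank gradient, cost of groups and the rank versus Heegaard genus problem}, J. Eur. Math. Soc. \textbf{14} (2012).
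\bibitem{BK} L.~Bartholdi and M.~Kassabov, \emph{Property (T) and many quotients}, arXiv preprint (2023).
\bibitem{BC} C.~Bordenave and B.~Collins, \emph{Eigenvalues of random lifts and polynomials of random permutation matrices}, Ann. of Math. \textbf{190} (2019).
\bibitem{FMW} M.~Fraczyk, S.~Mellick and A.~Wilkens, \emph{Poisson--Voronoi tessellations and fixed price in higher rank}, arXiv preprint (2023).
\bibitem{GJM} \L.~Grabowski, H.~Jard\'on-S\'anchez and S.~Mellick, \emph{Unimodular random graphs with property (T) have cost one}, arXiv:2506.19454.
\bibitem{Hall} P.~Hall, \emph{The Eulerian functions of a group}, Quart. J. Math. \textbf{7} (1936).
\bibitem{HRV} P.~de la Harpe, A.~G.~Robertson and A.~Valette, \emph{On the spectrum of the sum of generators for a finitely generated group}, Israel J. Math. \textbf{81} (1993).
\bibitem{HP} T.~Hutchcroft and G.~Pete, \emph{Kazhdan groups have cost 1}, Invent. Math. \textbf{221} (2020).
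\bibitem{Jez} U.~Jezernik, \emph{Representation and abelianization growth, particularly along expanding sequences}, arXiv:2610.37399.
\bibitem{Lac05} M.~Lackenby, \emph{Expanders, rank and graphs of groups}, Israel J. Math. \textbf{146} (2005).
\bibitem{Lac10} M.~Lackenby, \emph{Detecting large groups}, J. Algebra \textbf{324} (2010).
\bibitem{LW} A.~Lubotzky and B.~Weiss, \emph{Groups and expanders}, in: Expanding graphs, DIMACS Ser. Discrete Math. Theoret. Comput. Sci. \textbf{10}, Amer. Math. Soc., 1993.
\bibitem{MW} R.~Meshulam and A.~Wigderson, \emph{Expanders in group algebras}, Combinatorica \textbf{24} (2004).
\bibitem{MOP} S.~Mohanty, R.~O'Donnell and P.~Paredes, \emph{Explicit near-Ramanujan graphs of every degree}, Proc. 52nd ACM Symposium on Theory of Computing, 2020.
\bibitem{Sab} L.~Sabatini, \emph{Groups that produce expander graphs}, arXiv:2511.16479.
\bibitem{SP} J.-C.~Schlage-Puchta, \emph{A $p$-group with positive rank gradient}, J. Group Theory \textbf{15} (2012).
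\bibitem{Sha} Y.~Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. \textbf{141} (2000).
\bibitem{Tal} M.~Talagrand, \emph{An isoperimetric theorem on the cube and the Kintchine--Kahane inequalities}, Proc. Amer. Math. Soc. \textbf{104} (1988).
\end{thebibliography}

\end{document}
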